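\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dv}{div}

\title{Nonlocal minimal cones over embedded spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the spherical Bernstein problem for the fractional perimeter has a negative answer already in $\R^3$. For every $0<s\le 9/10$ there are infinitely many noncongruent $s$-minimal cones in $\R^3$ whose link is a smooth Jordan curve. In $\R^5$ and $\R^7$ we find infinitely many $s$-minimal cones over smoothly embedded spheres, for every $s\in(0,1)$. The cones are obtained as critical points in a compact class of symmetric sets with a slope constraint, which is then proved to be inactive.

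{\bf Keywords:} nonlocal minimal surfaces, minimal cones, spherical Bernstein problem.

{\bf AMS Subject Classifications:} 53A10, 35R11, 58E05
\end{abstract}

\maketitle

\section{Introduction}
We are concerned with the nonlocal minimal surface equation
\begin{equation}\label{eq}
H_E(X):=\mathrm{p.v.}\int_{\R^N}\frac{\chi_{E^c}(Y)-\chi_E(Y)}{|X-Y|^{N+s}}\,dY=0\qquad\text{on }\partial E,
\end{equation}
where $E\subset\R^N$ and $0<s<1$. It was introduced in \cite{CRS} as the Euler--Lagrange equation of the fractional perimeter
\[
\Per(E;U)=\frac12\iint_{\R^{2N}\setminus (U^c\times U^c)}\frac{|\chi_E(X)-\chi_E(Y)|}{|X-Y|^{N+s}}\,dX\,dY .
\]
Conical solutions describe the singularities of the other ones. By a \emph{regular $s$-minimal cone} we mean an open cone $E$ which has smooth boundary and satisfies \eqref{eq} away from the origin. Its \emph{link} is $\partial E\cap\Sp^{N-1}$.

For the classical perimeter, Chern's spherical Bernstein problem \cite{Ch} asks whether a minimal hypercone over an embedded sphere has to be flat. In other words, it asks whether an isolated conical singularity can be topologically invisible. Flatness is trivial for $N=3$, where the link is a geodesic, and is a theorem of Almgren \cite{Al} for $N=4$. Hsiang \cite{Hs} found counterexamples for $N=5,6,7$.

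Here we address the same question for \eqref{eq}. Most results on nonlocal cones concern minimizing or stable ones, see for instance \cite{SV,CCS,Ca,dPW}. The basic nonflat examples are the Lawson cones of D\'avila, del Pino and Wei \cite{DPW}. Their links are products of two spheres, so that in $\R^3$ they consist of two parallel circles. Surfaces of revolution are studied in \cite{DPW,GNT}. The min-max theory of \cite{CFS} produces nonlocal minimal hypersurfaces in closed manifolds, but it uses the intrinsic kernel of the manifold, which is not the one that governs cones, and it does not prescribe the topology. To our knowledge no nonflat regular $s$-minimal cone with spherical link was known, for any $N$ and $s$. We prove that they exist even in the lowest dimension, where there is no classical counterpart.

\begin{theorem}\label{T3}
Let $0<s\le 9/10$. There are infinitely many pairwise noncongruent regular $s$-minimal cones in $\R^3$ whose link is a smooth Jordan curve.
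\end{theorem}

These curves have the shape and the symmetries of the seam of a tennis ball. In particular the cones are not axially symmetric. In dimensions $5$ and $7$ no restriction on $s$ is needed.

\begin{theorem}\label{T57}
Let $0<s<1$ and $N\in\{5,7\}$. There are infinitely many pairwise noncongruent regular $s$-minimal cones in $\R^N$ whose link is homeomorphic to $\Sp^{N-2}$.
\end{theorem}

Both statements come from one criterion. Let $N=2m+1$, write $X=(x,y,z)\in\R^m\times\R^m\times\R$, and let
\[
E_0=\{|y|<|x|\}\subset\R^N
\]
be the product of the Simons cone with a line. Denote by $\langle\cdot\rangle$ the average over $(\omega,\omega')\in\Sp^{m-1}\times\Sp^{m-1}$, put $c=(\omega_1+\omega_1')/2$, and define
\begin{equation}\label{Lambda}
\Lambda(m,s)=\int_\R\Big\langle\frac{c\cosh\beta\sigma-1}{(\cosh\sigma-c)^{q}}\Big\rangle\,d\sigma,\qquad \beta=m-1-\frac s2,\quad q=m+\frac s2 .
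\end{equation}
The integral converges absolutely. When it is negative, the Simons cone is unstable at every scale.

\begin{theorem}\label{Tgen}
Let $m\ge1$ and $\Lambda(m,s)<0$. There is a sequence of pairwise noncongruent regular $s$-minimal cones in $\R^{2m+1}$, with links homeomorphic to $\Sp^{2m-1}$, which converges to $E_0$ in $L^1_{\rm loc}$. Each cone is invariant under $O(m)\times O(m)$ and is exchanged with its exterior by the map $(x,y,z)\mapsto(y,x,-z)$.
\end{theorem}

The geometric picture is Hsiang's: the link of $E_0$ has two singular points, and we resolve them in opposite ways. In \cite{Hs} the symmetry leads to an ordinary differential equation. Here it does not, and no shooting method is available. We use instead that the energy is even and has infinite index at $E_0$, as Corlette and Wald \cite{CW} did for harmonic maps, together with an argument of Clark--Kajikiya type \cite{Cl,Ka}.

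Such an argument says nothing about regularity or topology. For this reason we run it among graphs of slope at most one. Near the singular points this constraint means that the set is monotone in $|x|$ and in $|y|$. Monotonicity constraints are a known way of gaining compactness in semilinear problems, see \cite{ST}. The main work is to show that our constraint produces no Lagrange multiplier and that the two singularities really disappear.

The case $N=3$, $9/10<s<1$, is not settled here. The number $9/10$ is not optimal, but $\Lambda(1,s)\to+\infty$ as $s\to1$, so the method cannot cover the whole interval. It also gives no information for even $N$.

In Section \ref{S2} we set up the constrained problem and find its critical points. In Section \ref{S3} we show that they are regular cones and prove Theorem \ref{Tgen}. The sign of $\Lambda$ is computed in Section \ref{S4}, which yields Theorems \ref{T3} and \ref{T57}.

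\section{A constrained problem for symmetric cones}\label{S2}

Put $K(X)=|X|^{-N-s}$. We omit the set $U$ from differences of perimeters of sets which agree outside a bounded region. The first variation along the flow of $V\in C_c^\infty(\R^N;\R^N)$ is
\begin{equation}\label{first}
\delta\Per(E)[V]=\frac12\iint|\chi_E(X)-\chi_E(Y)|^2\big(\dv_X(KV(X))+\dv_Y(KV(Y))\big),
\end{equation}
with $K=K(X-Y)$. It equals $\int_{\partial E}H_E\,V\cdot\nu$ if $\partial E$ is smooth near the support of $V$, where $\nu$ is the outer normal. A set of locally finite fractional perimeter is \emph{stationary} if \eqref{first} vanishes for all $V$. Its density is
\[
\Theta_E(X)=\lim_{r\to0}r^{s-N}\int_{B_r^+(X,0)}X_{N+1}^{1-s}\,|\nabla \tilde u|^2,
\]
where $\tilde u$ is the Caffarelli--Silvestre extension of $\chi_E$ to $\R^{N+1}_+$. We collect the known results that will be used.

\begin{proposition}\label{known}\
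\begin{enumerate}[i)]
\item {\rm\cite[Section 6]{MSW}} Let $E$ be stationary and $X\in\R^N$. Then $\Theta_E(X)$ exists, and if it is zero then $\chi_E$ is a.e.\ constant near $X$. Along some sequence $r_j\to0$ the sets $(E-X)/r_j$ converge in $L^1_{\rm loc}$ to a stationary cone $C$, called a tangent cone, and $\Theta_C(0)=\Theta_E(X)$.
\item {\rm\cite[Section 6]{MSW}} If $E$ is a stationary cone, then $\Theta_E(X)\le\Theta_E(0)$. Equality implies that $E$ is invariant under the translations parallel to $X$.
\item {\rm\cite[Section 9]{CRS}, \cite[Theorem 1.1]{FV}} Let $E$ minimize the perimeter in a ball centered at $X\in\partial E$. If $\partial E$ is a Lipschitz graph near $X$, or if a tangent cone at $X$ is a half-space, then $\partial E$ is $C^\infty$ near $X$.
\item {\rm\cite{DPW}} The cone $\{|y|<\alpha|x|\}\subset\R^{2m}$, $\alpha>0$, is $s$-minimal if and only if $\alpha=1$. In that case, for a smooth normal perturbation $h$ with compact support in $\Sigma=\{|x|=|y|>0\}$, the second variation of the perimeter is
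\[
Q(h)=\iint_{\Sigma\times\Sigma}\frac{|h(X)-h(Y)|^2-|\nu(X)-\nu(Y)|^2h(X)^2}{|X-Y|^{2m+s}} .
\]
\end{enumerate}
\end{proposition}

For a cone $E$ we introduce the functional
\[
P(E)=\int_{E\cap\Sp^{N-1}}\int_{\Sp^{N-1}\setminus E}\kappa(|\omega-\omega'|),\qquad
\kappa(d)=\int_0^\infty\frac{\rho^{N-1}\,d\rho}{((1-\rho)^2+\rho d^2)^{\frac{N+s}2}} .
\]
The substitution $\rho=1+d\tau$ and differentiation under the integral sign give
\begin{equation}\label{kappa}
\lim_{d\to0}d^{N-1+s}\kappa(d)=c_0>0,\qquad |\kappa^{(j)}(d)|\le C d^{-j}\kappa(d)\quad(j=1,2).
\end{equation}
Hence, if both $\omega$ and $\omega'$ move along the flow of a smooth field $W$ on the sphere, the first two derivatives of the kernel, Jacobians included, are bounded by $C\kappa$. So along the flow $P$ changes by $\e\,\delta P(E)[W]+O(\e^2P(E))$, where $\delta P$ is given by the analogue of \eqref{first}.

\begin{lemma}\label{sphere}
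Let $E$ be a cone with $P(E)<\infty$. Then $E$ has locally finite perimeter, and $\Theta_E(0)=c_{N,s}P(E)$ with $c_{N,s}>0$. If $V\in C_c^\infty(\R^N\setminus\{0\};\R^N)$ and $W(\omega)$ is the tangential part of $\int_0^\infty V(\rho\omega)\rho^{N-2-s}d\rho$, then
$\delta\Per(E)[V]=\delta P(E)[W]$.
\end{lemma}
\begin{proof}
For a $0$-homogeneous function $u$ put $[u]^2=\frac12\iint|u(\omega)-u(\omega')|^2\kappa$. In polar coordinates
\[
\int_{B_R}\int_{\R^N}|u(X)-u(Y)|^2K=\frac{2R^{N-s}}{N-s}[u]^2 ,
\]
which gives the first claim. The other two are identities between quadratic forms in $u=\chi_E$. By approximation in $H^{s/2}(\Sp^{N-1})$ it is enough to check them when $u$ is smooth on the sphere. Then
\[
Lu(\rho\omega):=\int(u(\rho\omega)-u(Y))K\,dY=\rho^{-s}\int_{\Sp^{N-1}}(u(\omega)-u(\omega'))\kappa\,d\omega' .
\]
The two first variations are $-2\int_{\R^N}Lu\;V\cdot\nabla u$ and $-2\int_{\Sp^{N-1}}Lu\;W\cdot\nabla u$, and they coincide. The extension $\tilde u$ is $0$-homogeneous, so it has no flux through half-spheres. By Green's formula its energy in $B_1^+$ is a positive multiple of $\int_{B_1}u\,Lu=[u]^2/(N-s)$.
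\end{proof}

From now on $N=2m+1$. Put
\[
\xi=\frac{|x|+|y|}2,\qquad \eta=\frac{|y|-|x|}2 .
\]
Fix a smooth curve $\gamma=(\gamma_1,\gamma_2):[0,4]\to[0,\infty)\times\R$ which meets every ray of this half-plane once and transversally, and satisfies
\[
\gamma(t)=(t,1)\ \text{ on }[0,1],\qquad \gamma_1\ge1\ \text{ on }[1,3],\qquad \gamma(4-t)=(\gamma_1(t),-\gamma_2(t)).
\]
To $X\ne0$ we associate $\lambda>0$ and $(t,v)$ by $(\xi,z)=\lambda\gamma(t)$, $\eta=\lambda v$. The pair $(t,v)$ ranges over the closure of
\[
\Omega=\{0<t<4,\ |v|<\gamma_1(t)\}
\]
and determines $X$ up to dilations and to the action of $O(m)\times O(m)$. Our class is
\[
\K=\{g:[0,4]\to\R\ :\ g\text{ is $1$-Lipschitz},\ g(0)=0,\ g(4-t)=-g(t)\}.
\]
It is compact for the uniform norm $\|\cdot\|$, and its elements satisfy $|g|\le\gamma_1$. We let $E_g$ be the interior of the closure of the cone $\{v<g(t)\}$, and we write $P(g)=P(E_g)$. For $g=0$ we recover $E_0$.

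The map $(x,y,z)\mapsto(y,x,z)$ sends $E_g$ to the exterior of $E_{-g}$, so that $P$ is \emph{even}. The map
\[
\mathcal R(x,y,z)=(y,x,-z)
\]
sends $E_g$ to its own exterior. In the hyperplane $z=1$ and for $t\le1$, the graph of $g$ is the curve
\begin{equation}\label{null}
|x|=t-g(t),\qquad |y|=t+g(t).
\end{equation}
The constraint $|g'|\le1$ says that both coordinates are nondecreasing along it. Thus in the region $\{\xi<z\}$ the function $\chi_{E_g}$ is nondecreasing in $|x|$ and nonincreasing in $|y|$.

\begin{lemma}\label{basic}\
\begin{enumerate}[i)]
\item $P(g)$ and $\delta P(E_g)[W]$ are finite and continuous on $\K$. Moreover $|D\chi_{E_g}|(B_r(X))\le Cr^{N-1}$ for all $g$, $X$ and $r$.
\item Let $Z\subset \R^N$ be the closed cone corresponding to finitely many points of $\overline\Omega$. Let $0\le\zeta_r\le1$ be smooth, vanish near $Z$, equal $1$ at distance at least $r$ from $Z$, and satisfy $|\nabla\zeta_r|\le C/r$. Then $\delta\Per(E_g)[\zeta_rV]\to\delta\Per(E_g)[V]$ as $r\to0$, for all $V\in C_c^\infty(\R^N;\R^N)$.
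\end{enumerate}
\end{lemma}
\begin{proof}
Up to a null set $E_g=\{f<0\}$, where $f=\eta-\lambda g(t)$ is Lipschitz uniformly in $g$. The projection of $B_r(X)\cap\{|f|<h\}$ to the variables $(\xi,\eta,z)$ has measure at most $Chr^2$, because $\partial_\eta f=1$. Each orbit meets $B_r(X)$ in measure at most $Cr^{2m-2}$. Hence
\[
|B_r(X)\cap\{|f|<h\}|\le Chr^{N-1}.
\]
This gives the bound on $D\chi_{E_g}$, and also
\begin{equation}\label{growth}
\int_{B_r(X)}\int_{\R^N}|\chi_{E_g}(Y)-\chi_{E_g}(Y')|K\le C\int_{B_r(X)}|f|^{-s}\le Cr^{N-s}.
\end{equation}
In the same way, the pairs with $|\omega-\omega'|<h$ contribute $O(h^{1-s})$ to $P$ and to $\delta P$, uniformly in $g$. The contribution of the other pairs is continuous in $g$, and i) follows.

The set $Z$ is a cone over compact manifolds and has dimension at most $N-2$. So the support of $(1-\zeta_r)V$ is covered by $Cr^{2-N}$ balls of radius $r$. By \eqref{first} and \eqref{growth}, the first variation along this field is $O(r^{-1}r^{2-N}r^{N-s})=O(r^{1-s})$.
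\end{proof}

Integrating $\kappa$ over the orbits we can write
\[
P(g)=\int_{\Omega\cap\{v<g(t)\}}\int_{\Omega\cap\{v'>g(t')\}}k(p,p')\,dp'\,dp,\qquad p=(t,v),\quad p'=(t',v'),
\]
with $k$ symmetric and smooth off the diagonal. Let $\D$ be the derivative with respect to a simultaneous translation of $p$ and $p'$ in a fixed direction. By \eqref{kappa}, on compact subsets of $\Omega$,
\begin{equation}\label{k}
C^{-1}\le|p-p'|^{2+s}k(p,p')\le C,\qquad |\D k|+|\D^2k|\le Ck .
\end{equation}
In the next lemma $g+\phi$ need not belong to $\K$.

\begin{lemma}\label{outer}
Let $g\in\K$ and let $J$ be a compact interval over which the graph of $g$ lies in $\Omega$. There is a linear functional $\ell_g$ on the Lipschitz functions $\phi$ supported in $J$ such that $|\ell_g(\phi)|\le C\|\phi\|_{W^{s,1}(\R)}$ and
\begin{equation}\label{taylor}
-C\|\phi\|\,\|\phi\|_{W^{s,1}(\R)}\le P(g+\phi)-P(g)-\ell_g(\phi)\le C\|\phi'\|^2
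\end{equation}
whenever $\|\phi\|$ is small and $\|\phi'\|\le3$. The constants are locally uniform in $g$. Moreover $\ell_g(\phi)$ is continuous under uniform convergence of $g$ and $\phi$ with $\|\phi'\|$ bounded.
\end{lemma}
\begin{proof}
Take $\theta\in C_c^\infty(\Omega;[0,1])$ equal to $1$ near the graph over $J$, and put $k_0=\theta(p)\theta(p')k$. When $g$ is replaced by $g+\phi$, the contribution of $k-k_0$ changes by $\int_J\int_g^{g+\phi}b\,dv\,dt$. Here $b$ is smooth near the graph, does not depend on $\phi$, and depends continuously on $g$. This term has all the required properties.

The contribution of $k_0$ is $\iint F(t,t',g(t),g(t'))\,dt\,dt'$, where
\[
F(t,t',a,a')=\int_{-\infty}^a\int_{a'}^{\infty}k_0\,dv'\,dv .
\]
Let $\D=\partial_a+\partial_{a'}$. For $|a-a'|\le4|t-t'|$ and $j\le2$, \eqref{k} gives
\[
|\D^jF|\le \frac C{|t-t'|^{s}},\qquad|\D^jF_a|\le \frac C{|t-t'|^{1+s}},\qquad 0\le-F_{aa'}\le \frac C{|t-t'|^{2+s}} .
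\]
Write $\phi_1=\phi(t)$, $\phi_2=\phi(t')$. Along $g+\e\phi$, the first and second derivatives of the integrand are
\begin{gather*}
F_a\,(\phi_1-\phi_2)+\D F\,\phi_2,\\
-F_{aa'}\,(\phi_1-\phi_2)^2+\D F_a\,(\phi_1^2-\phi_2^2)+\D^2F\,\phi_2^2 .
\end{gather*}
The claims follow from Taylor's formula and dominated convergence. For the lower bound in \eqref{taylor} one discards the nonnegative term containing $F_{aa'}$.
\end{proof}

The assumption on $\Lambda$ is used only in the following lemma.

\begin{lemma}\label{negative}
Let $\Lambda(m,s)<0$. For every $n\in\mathbb N$ and $\e>0$ there is an odd continuous map from $\Sp^n$ to $\{g\in\K:\|g\|<\e,\ P(g)<P(0)\}$.
\end{lemma}
\begin{proof}
On $\Sigma$ one has $\nu(X)\cdot\nu(Y)=X\cdot Y/(|X||Y|)$, and this quantity is distributed as $c$ in \eqref{Lambda}. After symmetrization the numerator in $Q$ is $c\,(h(X)^2+h(Y)^2)-2h(X)h(Y)$. Take $h=|X|^{-\beta}\psi(\log|X|)$ with $\psi\in C_c^\infty(\R)$, and put $|Y|=e^\sigma|X|$, so that $|X-Y|^2=2|X||Y|(\cosh\sigma-c)$. Up to a positive factor, $Q(h)$ equals
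\[
2\Lambda\|\psi\|_{L^2}^2+\int_\R\|\psi(\cdot+\sigma)-\psi\|_{L^2}^2\big\langle(\cosh\sigma-c)^{-q}\big\rangle d\sigma\le2\Lambda\|\psi\|_{L^2}^2+C\|\psi'\|_{L^2}^2 .
\]
Dilating a fixed $(n+1)$-dimensional space of functions $\psi$, we make $Q$ negative definite on it.

The sets $C_\phi=\{\eta<\phi(\xi)\}\subset\R^{2m}$, with $\phi\in C_c^\infty(0,\infty)$ small, are exactly the radial normal perturbations of the Simons cone $C_0$. So there is a small sphere $S$, in an $(n+1)$-dimensional space of such functions, on which $\|\phi'\|\le1$ and $\Per(C_\phi)-\Per(C_0)<0$.

For $\phi\in S$ and small $r$, let $g_{\phi,r}\in\K$ be equal to $r\phi(t/r)$ on $[0,2]$. Only pairs with one point within distance $Cr$ of a pole $(0,0,\pm1)$ contribute to $P(g_{\phi,r})-P(0)$. For large $R$, those whose other point is at distance more than $Rr$ from that pole give $O(r^{2m-s}R^{-s})$. For the remaining ones we project centrally to $z=\pm1$, rescale by $r$ and use \eqref{kappa}. Letting $r\to0$ and then $R\to\infty$ we obtain
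\[
r^{s-2m}\big(P(g_{\phi,r})-P(0)\big)\to2c_0\big(\Per(C_\phi)-\Per(C_0)\big)
\]
uniformly on $S$. Hence $\phi\mapsto g_{\phi,r}$ is the required map when $r$ is small.
\end{proof}

Following \cite{DM}, we say that $g\in\K$ is \emph{noncritical} if there are a neighborhood $U$ of $g$ in $\K$, numbers $\tau_0,a>0$ and a continuous map $h:[0,\tau_0]\times U\to\K$ such that
\begin{equation}\label{noncrit}
\|h(\tau,\tilde g)-\tilde g\|\le\tau,\qquad P(h(\tau,\tilde g))\le P(\tilde g)-a\tau .
\end{equation}
Otherwise $g$ is \emph{critical}. Clearly $g$ is critical if and only if $-g$ is.

\begin{proposition}\label{clark}
Let $\Lambda(m,s)<0$. For every $\e>0$ there is a critical point $g\in\K$ with $0<\|g\|\le4\e$ and $P(g)\le P(0)$.
\end{proposition}
\begin{proof}
Let $A\subset\K\setminus\{0\}$ be a compact set of noncritical points. We claim that there are $a>0$ and an odd continuous map $T:\K\to\K$ with
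\begin{equation}\label{T}
P(Tg)\le P(g)-a\|Tg-g\|\ \text{ on }\K,\qquad P(Tg)<P(g)\ \text{ on }A .
\end{equation}
Cover $A$ by finitely many open sets $U_i$ as in \eqref{noncrit}, with $U_i\cap(-U_i)=\emptyset$. Choose small continuous functions $\theta_i\ge0$, compactly supported in $U_i$, with $\sum\theta_i>0$ on $A$. Extend $g\mapsto h_i(\theta_i(g),g)$ oddly to $-U_i$ and by the identity elsewhere. The composition of these maps satisfies \eqref{T}.

Assume now that the statement is false. Let $T_1$ and $a_1$ correspond to $A_1=\{\e\le\|g\|\le4\e,\ P\le P(0)\}$. The set $B=\{P\le P(0)-2a_1\e\}$ is compact, symmetric and does not contain $0$. Evaluation at finitely many points therefore gives an odd continuous map $B\to\R^n\setminus\{0\}$ for some $n$.

Let $\Gamma:\Sp^n\to\K$ be given by Lemma \ref{negative}, and put $p=\max P\circ\Gamma<P(0)$. Let $T_2$ correspond to $A_2=\{\|g\|\le\e,\ P\le p\}$. Taking $U_i\subset\{\|g\|<3\e/2\}$ and $\theta_i<\e/2$, we arrange that $T_2$ maps the ball $\{\|g\|<2\e\}$ into itself and fixes all other points.

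The map $T_1\circ T_2$ decreases $P$ strictly, hence by a fixed amount, on the compact set $\{\|g\|\le4\e,\ P\le p\}$. So there is $j$ such that every orbit starting on $\Gamma(\Sp^n)$ reaches $\{\|g\|>4\e\}$ within $j$ steps. While it crosses the region $2\e\le\|g\|\le4\e$ it is moved only by $T_1$. By \eqref{T} it then enters $B$, and it stays there. Thus $(T_1\circ T_2)^j\circ\Gamma$ is an odd map from $\Sp^n$ to $B$, against the Borsuk--Ulam theorem.
\end{proof}

\section{From critical points to regular cones}\label{S3}

Let $g\in\K$ with $\|g\|<1$, and set
\[
\delta=\max\{t\in[0,1]:|g(t)|=t\}\le\|g\|,\qquad I=(\delta,4-\delta).
\]
On $[0,\delta]$ either $g(t)=t$ or $g(t)=-t$, and $\partial E_g$ has no points with $t<\delta$. Over $I$ the graph lies in $\Omega$, so $\ell_g$ is a distribution on $I$. Let $\mu$ be a primitive of it:
\[
\ell_g(\phi)=-\int_I\mu\,\phi'\,dt .
\]
Since $\|\chi_{(a,b)}\|_{W^{s,1}}\le C(b-a)^{1-s}$, Lemma \ref{outer} shows that $\mu$ is a locally H\"older continuous function. The symmetry $\mathcal R$ gives $\mu(4-t)=\mu(t)$. Where $g$ is smooth so is $\mu$, and
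\begin{equation}\label{mu}
\mu'(t)=\mathrm{p.v.}\int_\Omega(\chi_{E_g^c}-\chi_{E_g})(p')\,k\big((t,g(t)),p'\big)\,dp'=\varpi(t)H_{E_g}(X(t)).
\end{equation}
Here $\varpi$ is smooth and positive, and $X(t)$ is a boundary point with coordinates $(t,g(t))$ and $\lambda=1$.

The function $\mu$ will be the Lagrange multiplier of the constraint $|g'|\le1$. It obeys a maximum principle on the set where the constraint is saturated.

\begin{lemma}\label{key}
There is $\e_0\in(0,1/40)$ with the following property. If $\|g\|\le\e_0$, $g'\equiv\pm1$ near $t_0\in I$ and $\mu'(t_0)=0$, then $\pm\mu''(t_0)>0$.
\end{lemma}
\begin{proof}
By symmetry we may assume $g'\equiv1$ near $t_0$ and $t_0\le2$. Write $E=E_g$.

\subsubsection*{Case $t_0\le1/2$}
By \eqref{null} we can take $X(t)=((t-g)e_1,(t+g)e_1,1)$. Near $X=X(t_0)$ the set $E$ is invariant in the direction $y_1$, and $X(t)$ moves in that direction. By \eqref{mu} it is enough to prove $\partial_{y_1}H_E(X)>0$.

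The measure $\mathfrak m=-\partial_{y_1}\chi_E$ vanishes near $X$ and is odd in $y_1$. If $X^*$ is the reflection of $X$ across $\{y_1=0\}$, then
\[
\partial_{y_1}H_E(X)=2\int K(X-Y)\,d\mathfrak m(Y)=2\int_{\{y_1>0\}}\big(K(X-Y)-K(X^*-Y)\big)\,d\mathfrak m(Y).
\]
Put $b=t_0+g(t_0)\in(0,1)$, so that $|X-X^*|=2b$. The segment $[X,X^*]$ stays at a fixed distance from $\{\xi\ge z\}$. By Lemma \ref{basic} i), this region contributes at least $-Cb$. In $\{\xi<z,\ y_1>0\}$ both the integrand and $\mathfrak m$ are nonnegative.

For a small $r>0$ consider the box of the points $Y=(x,y,z)$ with
\[
|x-(b+3r)e_1|<r,\quad |(y_2,\dots,y_m)|<r,\quad|z-1|<r,\quad b+\tfrac r2<y_1<b+5r .
\]
If $\e_0$ is small compared with $r$, every segment of the box parallel to the $y_1$-axis starts in $E$ and ends outside it. So the box has $\mathfrak m$-measure at least $C^{-1}r^{N-1}$. In the box $|X-Y|$ is comparable to $r$, and $|X^*-Y|^2\ge|X-Y|^2+2br$. Hence the integrand is at least $C^{-1}br^{-N-s}$ there, and
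\[
\partial_{y_1}H_E(X)\ge(C^{-1}r^{-1-s}-C)\,b .
\]
We fix $r$ so that this is positive, and then $\e_0$.

\subsubsection*{Case $1/2\le t_0\le2$}
Let $r<1/20$, $J=(t_0-r,t_0+r)$ and $g_0(t)=g(t_0)+t-t_0$. The function $w=g_0-g$ is nondecreasing and vanishes near $t_0$. Replace $g$ by $g_0$ on $J$, and call $h(t)$ the integral in \eqref{mu} for the modified set. Its boundary over $J$ is smooth with uniform bounds, so $|h'(t_0)|\le C_r$ independently of $g$. For $t$ near $t_0$,
\[
\mu'(t)=h(t)+2\int_J\int_0^{w(t')}k\big((t,g_0(t)),(t',g_0(t')-a)\big)\,da\,dt' .
\]
On the integrand $\partial_t=\D-\partial_{t'}$, where $\D$ is taken in the direction $(1,1)$. Integrating by parts in $t'$ and using \eqref{k}, we get
\[
\mu''(t_0)\ge C^{-1}\int_J\frac{w'(t')\,dt'}{|t'-t_0|^{2+s}}-C\int_J\frac{|w(t')|\,dt'}{|t'-t_0|^{2+s}}-C_r ,
\]
with $C$ independent of $r$. By Fubini's theorem the second integral is at most $r$ times the first. We fix $r$ so small that the second term is at most half of the first. If $4\e_0<r$, then $w(t_0+4\e_0)\ge2\e_0$, so the first integral is at least $2\e_0(4\e_0)^{-2-s}$. Therefore $\mu''(t_0)>0$ for small $\e_0$.
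\end{proof}

\begin{proposition}\label{stationary}
If $g$ is critical and $\|g\|\le\e_0$, then $E_g$ is stationary in $\R^N$, and $t\pm g(t)$ are strictly increasing on $I$.
\end{proposition}
\begin{proof}
Changing the sign of $g$ if necessary, we assume $g(t)=-t$ on $[0,\delta]$.

\subsubsection*{Step 1: the multiplier}
Let $S_\pm$ be the support in $(\delta,2)$ of the measure $(1\mp g')\,dt$. Both sets are nonempty because $\|g\|$ is small. We claim that $\sup_{S_+}\mu\le\inf_{S_-}\mu$.

Otherwise there are disjoint compact intervals $J_\pm\subset(\delta,2)$ with $\int_{J_\pm}(1\mp g')>0$ and $\min_{J_+}\mu>\max_{J_-}\mu$. For $\tilde g\in\K$ near $g$ define $\tilde\phi$ by $\tilde\phi(0)=0$, $\tilde\phi(4-t)=-\tilde\phi(t)$ and
\[
\tilde\phi'=\frac{(1-\tilde g')\chi_{J_+}}{\int_{J_+}(1-\tilde g')}-\frac{(1+\tilde g')\chi_{J_-}}{\int_{J_-}(1+\tilde g')}\qquad\text{on }(0,2).
\]
The function $\tilde\phi$ is uniformly Lipschitz, is supported in a fixed compact subset of $I$, and depends continuously on $\tilde g$. Moreover $\tilde g+\tau\tilde\phi\in\K$ for small $\tau\ge0$. At $\tilde g=g$ we have $\ell_g(\tilde\phi)=-2\int_\delta^2\mu\tilde\phi'<0$. By Lemma \ref{outer}, \eqref{noncrit} holds after a rescaling of $\tau$, which is impossible.

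So we can add a constant to $\mu$ in such a way that $\mu\le0$ on $S_+$ and $\mu\ge0$ on $S_-$. Then, in all of $I$,
\[
g'=1\ \text{ on }\{\mu>0\},\qquad g'=-1\ \text{ on }\{\mu<0\}.
\]
By Lemma \ref{key}, $\mu$ has neither a positive local maximum nor a negative local minimum. So every component of $\{\mu\ne0\}$ reaches $\partial I$, and its length is at most $2\e_0$. It follows that
\[
\{\mu\ne0\}=(\delta,b)\cup(4-b,4-\delta)\qquad\text{for some }b\in[\delta,\delta+2\e_0].
\]

\subsubsection*{Step 2: stationarity over $(b,4-b)$}
Let $W$ be a smooth field on the sphere supported where $b<t<4-b$. We show that $\delta P(E_g)[W]=0$. By averaging we may assume that $W$ is $O(m)\times O(m)$-equivariant. Its flow then sends the graph of $g$ to the graph of $g+\phi_\tau$, where $\phi_\tau$ is supported in a fixed compact subset of $(b,4-b)$, $\|\phi_\tau\|\le C|\tau|$ and $\|\phi_\tau'\|\le3$. Hence $\ell_g(\phi_\tau)=0$ and $\|\phi_\tau\|_{W^{s,1}}\le C|\tau|^{1-s}$. By \eqref{taylor},
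\[
P(g+\phi_\tau)\ge P(g)-C|\tau|^{2-s}
\]
for both signs of $\tau$, which proves the claim.

Let $Z$ correspond to the points of the graph with $t=\delta,b,4-b,4-\delta$. Let $\Sigma_0$ be the part of $\partial E_g$ over $\{\mu\ne0\}$, which is smooth or empty. By Lemma \ref{sphere}, a partition of unity and Lemma \ref{basic} ii),
\begin{equation}\label{rest}
\delta\Per(E_g)[V]=\lim_{r\to0}\int_{\Sigma_0}\zeta_r\,H_{E_g}\,V\cdot\nu\qquad\text{for all }V\in C_c^\infty(\R^N;\R^N).
\end{equation}

\subsubsection*{Step 3: $b=\delta$}
Suppose $b>\delta$. Since $|g|<t$ on $(\delta,b)$, necessarily $\delta>0$, and $g'=1$, $\mu>0$ on this interval. As $\mu(b)=0$, the derivative $\mu'$ is negative at points arbitrarily close to $b$. By Lemma \ref{key} it can only cross zero upwards, so $\mu'<0$ on all of $(\delta,b)$. Thus $H_{E_g}<0$ on the upper half of $\Sigma_0$. That half lies in $\{|x|=2\delta z,\ |y|\le4\e_0z\}$, and $E_g$ is on the side $|x|>2\delta z$.

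Let $a$ be smooth, with $a=1$ on $[0,1/8]$ and $a=0$ on $[1/4,\infty)$. In the hyperplane $z=1$ take the field $(a(|x|)x,\,a(|y|)y)$, multiplied by an invariant cutoff which equals $1$ on $\{|x|,|y|\le1/2\}$ and is supported in $\{|x|,|y|<1\}$. Project it centrally to the upper hemisphere, and extend it by $\mathcal R$ to a smooth field $W$ on the sphere.

If $\|\tilde g\|<1/8$, the flow of $W$ acts on the curve \eqref{null} of $\tilde g$ by applying the same increasing map to $|x|$ and to $|y|$. So, for both signs of the time $\tau$, it produces an element of $\K$. This element depends continuously on $(\tau,\tilde g)$ and is within $C|\tau|$ of $\tilde g$. Since $g$ is critical, Lemma \ref{basic} i) forces $\delta P(E_g)[W]=0$.

On the other hand $W\cdot\nu<0$ on the upper half of $\Sigma_0$, so that $H_{E_g}W\cdot\nu>0$ on both halves by symmetry. Apply \eqref{rest} and Lemma \ref{sphere} to $V(\rho\omega)=\theta(\rho)W(\omega)$, with $0\le\theta\in C_c^\infty(0,\infty)$ not identically zero. We get $\delta P(E_g)[W]>0$, a contradiction.

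Hence $\Sigma_0=\emptyset$, and \eqref{rest} says that $E_g$ is stationary. Finally $\mu\equiv0$, so by Lemma \ref{key} there is no subinterval of $I$ on which $g'\equiv\pm1$.
\end{proof}

In order to use Proposition \ref{known} iii) we have to pass from stationarity to local minimality. This is done by a localized version of the calibration argument of \cite{Cab,Pa}. Here we write $X=(X',X_N)$.

\begin{lemma}\label{calib}
Let $E$ be stationary. Assume that $E=\{X_N<f(X')\}$ near the origin, where $f$ is continuous, $f(0)=0$, and $(|X'|+|f(X')|)^{-N-s}$ is not integrable near $X'=0$. Then $E$ minimizes the perimeter in $B_r$ for small $r$.
\end{lemma}
\begin{proof}
Let the representation hold in a cylinder $U=B'\times(-2a,2a)$, with $|f|<a$ on $B'$. Extend $f$ by zero outside $B'$, and put
\[
d(X)=f(X')-X_N,\qquad \hat E=\{d>0\},\qquad \sigma(X,Y)=\operatorname{sign}(d(X)-d(Y)).
\]
The functional
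\[
\mathcal C(\psi)=\frac12\iint\sigma(X,Y)\,(\psi(X)-\psi(Y))\,K(X-Y)
\]
is bounded on $W^{s,1}(\R^N)$ and invariant under vertical translations. So it vanishes on vertical derivatives of test functions. By mollification, for compactly supported $\psi$ it depends only on $\int\psi\,dX_N$.

Let $F$ have locally finite perimeter, with $F\triangle E\Subset U$. Put $\psi=\chi_F-\chi_E$ and $\chi_{\hat F}=\chi_{\hat E}+\psi$. Since $|\chi_{\hat E}(X)-\chi_{\hat E}(Y)|=\sigma\,(\chi_{\hat E}(X)-\chi_{\hat E}(Y))$, we have
\begin{equation}\label{cal}
\Per(F)-\Per(E)=\mathcal C(\psi)+\int\psi h+R(F),\qquad R(F)=\int_{\hat F}\int_{\hat F^c}(1-\sigma)K\ge0 .
\end{equation}
Here $h=2K*(\chi_{\hat E}-\chi_E)$ is smooth in $U$.

Given $\psi_0\in C_c^\infty(U)$, let $\Psi=\int\psi_0\,dX_N$, and let $F$ be obtained by replacing $f$ with $f+\tau\Psi$. This is an inner variation, so the left-hand side of \eqref{cal} is $o(\tau)$. The right-hand side is at least
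\[
\tau\Big(\mathcal C(\psi_0)+\int\psi_0(X)\,h(X',f(X'))\,dX\Big)-C\tau^2 .
\]
As $\tau$ has either sign, the bracket vanishes. By density the same holds for all $\psi_0\in W^{s,1}$ with compact support in $U$. So, when $F\triangle E\subset B_r$, \eqref{cal} gives
\[
\Per(F)-\Per(E)\ge R(F)-C\int|\psi|\,|d| ,
\]
with $C$ independent of small $r$.

In $R(F)$ keep only the pairs formed by a point $X\in F\triangle E$ and a point $Y$ with $|Y'|>r$ and $d(Y)$ between $0$ and $d(X)$. For them the factor $1-\sigma$ equals $2$. With $\rho(r)=r+\sup_{|X'|<r}|f|$ we find
\[
R(F)\ge C^{-1}\int|\psi|\,|d|\ \int_{|Y'|>r}\frac{dY'}{(|Y'|+|f(Y')|+\rho(r))^{N+s}} .
\]
The last integral tends to $+\infty$ as $r\to0$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tgen}]
Let $g$ be a critical point with $0<\|g\|\le\e_0$ and $P(g)\le P(0)$, given by Proposition \ref{clark}. By Proposition \ref{stationary} the cone $E=E_g$ is stationary.

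We first show that $\delta>0$. Suppose $\delta=0$. Then $\chi_E$ is not constant near the pole $e=(0,0,1)$, so a tangent cone $C$ at $e$ has positive density. Along a subsequence the functions $g(r_j\,\cdot)/r_j$ converge locally uniformly, and since $C$ is a cone the limit is linear. Hence $C=\{|y|<\alpha|x|\}$ with $0<\alpha<\infty$. By Proposition \ref{known} iv), $C=E_0$. Lemma \ref{sphere} now gives
\[
\Theta_E(e)=\Theta_{E_0}(0)=c_{N,s}P(0)\ge c_{N,s}P(g)=\Theta_E(0).
\]
By Proposition \ref{known} ii) the cone $E$ is invariant in the direction $e$. It then coincides with its tangent cone $E_0$, against $g\ne0$.

So $\delta>0$, and we may assume $g(t)=-t$ on $[0,\delta]$. Over $I$ the boundary is locally a Lipschitz graph. It is smooth there by Lemma \ref{calib} and Proposition \ref{known} iii).

Up to dilations and symmetries, the only other point of $\partial E\setminus\{0\}$ is $X_0=(2\delta e_1,0,1)$. Since $t+g(t)$ is strictly increasing on $I$, near $X_0$ we have
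\[
E=\{|x|>z\,\varphi(|y|/z)\},
\]
with $\varphi$ continuous and increasing, and $\varphi(0)=2\delta$. In particular $\partial E$ is a continuous graph in the direction $x_1$.

Take a tangent cone $C$ at $X_0$. Along a subsequence the monotone functions $(\varphi(r_j\,\cdot)-2\delta)/r_j$ converge pointwise in $[0,\infty]$. As $C$ is a cone, we obtain
\[
C=\{x_1-2\delta z>\alpha|y|\},\qquad 0\le\alpha\le\infty .
\]
The value $\alpha=\infty$ is excluded because $C$ has positive density. If $0<\alpha<\infty$, then $C$ is convex and is not a half-space. So $H_C>0$ at its smooth points, against stationarity. Thus $\alpha=0$ and $C$ is a half-space.

It also follows that $\varphi(2r_j)-2\delta=o(r_j)$. Hence the function $f$ which describes the graph around $X_0$ satisfies $|f|\le C_1r_j$ on the ball of radius $r_j$. The integral of $(|X'|+|f|)^{-N-s}$ over this ball is at least a multiple of $r_j^{-1-s}$, so Lemma \ref{calib} applies. By Proposition \ref{known} iii), $\partial E$ is smooth at $X_0$. Therefore $E$ is a regular $s$-minimal cone.

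Its link is obtained from $\Sp^{m-1}\times\Sp^{m-1}\times[\delta,4-\delta]$ by collapsing the second factor at $t=\delta$, where $y=0$, and the first factor at $t=4-\delta$, where $x=0$. This is the join $\Sp^{m-1}*\Sp^{m-1}=\Sp^{2m-1}$.

Letting $\e\to0$ in Proposition \ref{clark} we get a sequence of such cones which converges to $E_0$. The $O(N)$-orbit of each of them is compact in $L^1_{\rm loc}$ and does not contain $E_0$, whose link is singular. So each orbit contains only finitely many terms, and a subsequence consists of pairwise noncongruent cones.
\end{proof}

\section{Instability of the Simons cones}\label{S4}

By Theorem \ref{Tgen} it remains to check that $\Lambda(m,s)<0$. For small $s$, instability is known from \cite[Theorem 4]{DPW}, see also \cite{Ca}. We need it in explicit ranges.

\begin{proof}[Proof of Theorem \ref{T3}]
For $m=1$ the variable $c$ takes the values $1,-1,0$ with weights $\frac14,\frac14,\frac12$. Putting $\sigma=2\tau$ in the first two terms, we get
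\[
2^q\Lambda(1,s)=\int_0^\infty\frac{\cosh s\tau-1}{\sinh^{2+s}\tau}\,d\tau-\int_0^\infty\frac{\cosh s\tau+1}{\cosh^{2+s}\tau}\,d\tau-\int_0^\infty\Big(\frac2{\cosh\sigma}\Big)^{1+\frac s2}d\sigma .
\]
In the first integral use $\cosh s\tau-1\le s^2(\cosh\tau-1)$ and the variable $u=\tanh(\tau/2)$. Then $du=d\tau/(1+\cosh\tau)$ and $\sinh\tau\ge2u$, so the integral is at most $s^22^{-s}/(1-s)$.

The second integral is at least $2\int_0^\infty\cosh^{-3}\tau\,d\tau=\pi/2$. The third one equals $2\int_0^{\pi/2}(2\cos\theta)^{s/2}d\theta$. It is at least $\pi$ by Jensen's inequality, because $\int_0^{\pi/2}\log(2\cos\theta)\,d\theta=0$. Therefore
\[
2^q\Lambda(1,s)\le\frac{s^22^{-s}}{1-s}-\frac{3\pi}2 .
\]
The fraction is increasing in $s$, and at $s=9/10$ it is less than $4.4<3\pi/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T57}]\
\subsubsection*{Case $N=5$}
Here $m=2$, $0<\beta<1$ and $q=2+s/2$. Fix $c<1$ and put $u=\sqrt2\sinh(\sigma/2)$, $a=1-c$. Then $\cosh\sigma-c=u^2+a$ and $c\cosh\beta\sigma-1\le u^2-a$. The mean of $u^2$ with respect to $(u^2+a)^{-q}du$ is $a/(2q-3)=a/(1+s)$. Since $d\sigma/du$ decreases with $|u|$, the mean with respect to $(u^2+a)^{-q}d\sigma$ is not larger. So the integral in $\sigma$ is negative for every $c<1$, and $\Lambda(2,s)<0$.

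\subsubsection*{Case $N=7$}
Here $m=3$, $\beta=2-s/2$ and $q=3+s/2$. The variable $c$ has density $1-|c|$ on $[-1,1]$. Its odd moments vanish, and
\[
\frac{4^l\langle c^{2l}\rangle}{(2l)!}=\frac1{(3/2)_l\,(l+1)!},
\]
where $(\cdot)_l$ is the Pochhammer symbol. Since $\langle c\rangle=0$, formula \eqref{Lambda} defines a holomorphic function of $s$ in the strip $-2<\operatorname{Re}s<1$.

For $-2<s<-1$ the two terms of the numerator can be integrated separately. We expand them in powers of $c$, which after averaging gives series with nonnegative terms, and use
\[
\int_\R\frac{\cosh b\sigma}{\cosh^p\sigma}\,d\sigma=\frac{2^{p-1}}{\Gamma(p)}\,\Gamma\Big(\frac{p+b}2\Big)\Gamma\Big(\frac{p-b}2\Big).
\]
With $a=\frac12+\frac s4$, the result is
\begin{align*}
\frac{\Gamma(q)}{2^{q-1}}\Lambda(3,s)&=\sum_{l\ge1}\frac{l\,\Gamma(l+s/2)}{(3/2)_l}-\sum_{l\ge0}\frac{\Gamma(l+1+a)^2}{(3/2)_l\,(l+1)!}\\
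&=\tfrac23\,\Gamma(1+\tfrac s2)\,{}_2F_1(2,1+\tfrac s2;\tfrac52;1)-\tfrac12\,\Gamma(a)^2\big({}_2F_1(a,a;\tfrac12;1)-1\big).
\end{align*}
Gauss's summation formula turns this into
\[
(1-s^2)\frac{\Gamma(q)}{2^{q-1}}\Lambda(3,s)=-2\,\Gamma\Big(1+\frac s2\Big)+\frac{\Gamma(a)^2}2\Big(1-s^2+\frac{\sqrt\pi\,s^2\,\Gamma(\frac{3-s}2)}{4\,\Gamma(1-\frac s4)^2}\Big).
\]
By analytic continuation the identity holds for $0<s<1$. In this range
\[
\Gamma(1+\tfrac s2)>0.88,\qquad\Gamma(a)^2\le\pi,\qquad\Gamma(\tfrac{3-s}2)\le1\le\Gamma(1-\tfrac s4).
\]
So the right-hand side is less than $-1.76+\pi/2<0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Al} F.~J.~Almgren, \emph{Some interior regularity theorems for minimal surfaces and an extension of Bernstein's theorem}, Ann. of Math. 84 (1966).
\bibitem{Cab} X.~Cabr\'e, \emph{Calibrations and null-Lagrangians for nonlocal perimeters and an application to the viscosity theory}, Ann. Mat. Pura Appl. 199 (2020).
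\bibitem{CCS} X.~Cabr\'e, E.~Cinti, J.~Serra, \emph{Stable $s$-minimal cones in $\R^3$ are flat for $s\sim1$}, J. Reine Angew. Math. 764 (2020).
\bibitem{CRS} L.~Caffarelli, J.-M.~Roquejoffre, O.~Savin, \emph{Nonlocal minimal surfaces}, Comm. Pure Appl. Math. 63 (2010).
\bibitem{Ca} M.~Caselli, \emph{Stable $s$-minimal cones in $\R^2$ are flat for $s\sim0$}, Nonlinear Anal. (2025).
\bibitem{CFS} M.~Caselli, E.~Florit-Simon, J.~Serra, \emph{Yau's conjecture for nonlocal minimal surfaces}, arXiv:2306.07100.
\bibitem{Ch} S.~S.~Chern, \emph{Differential geometry: its past and its future}, Actes du Congr\`es International des Math\'ematiciens (Nice, 1970), vol.~1.
\bibitem{Cl} D.~C.~Clark, \emph{A variant of the Lusternik--Schnirelman theory}, Indiana Univ. Math. J. 22 (1972).
\bibitem{CW} K.~Corlette, R.~M.~Wald, \emph{Morse theory and infinite families of harmonic maps between spheres}, Comm. Math. Phys. 215 (2001).
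\bibitem{DPW} J.~D\'avila, M.~del Pino, J.~Wei, \emph{Nonlocal $s$-minimal surfaces and Lawson cones}, J. Differential Geom. 109 (2018).
\bibitem{DM} M.~Degiovanni, M.~Marzocchi, \emph{A critical point theory for nonsmooth functionals}, Ann. Mat. Pura Appl. 167 (1994).
\bibitem{dPW} M.~del Pino, J.~Wei, \emph{Minimality of the Simons cone and entire minimal graphs for the fractional perimeter}, arXiv:2612.00928.
\bibitem{FV} A.~Figalli, E.~Valdinoci, \emph{Regularity and Bernstein-type results for nonlocal minimal surfaces}, J. Reine Angew. Math. 729 (2017).
\bibitem{GNT} C.~Gambicchia, M.~Novaga, M.~Talluri, \emph{Rotationally symmetric fractional minimal surfaces}, arXiv:2611.32252.
\bibitem{Hs} W.-Y.~Hsiang, \emph{Minimal cones and the spherical Bernstein problem, I}, Ann. of Math. 118 (1983).
\bibitem{Ka} R.~Kajikiya, \emph{A critical point theorem related to the symmetric mountain pass lemma and its applications to elliptic equations}, J. Funct. Anal. 225 (2005).
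\bibitem{MSW} V.~Millot, Y.~Sire, K.~Wang, \emph{Asymptotics for the fractional Allen--Cahn equation and stationary nonlocal minimal surfaces}, Arch. Ration. Mech. Anal. 231 (2019).
\bibitem{Pa} V.~Pagliari, \emph{Halfspaces minimise nonlocal perimeter: a proof via calibrations}, Ann. Mat. Pura Appl. 199 (2020).
\bibitem{SV} O.~Savin, E.~Valdinoci, \emph{Regularity of nonlocal minimal cones in dimension 2}, Calc. Var. Partial Differential Equations 48 (2013).
\bibitem{ST} E.~Serra, P.~Tilli, \emph{Monotonicity constraints and supercritical Neumann problems}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 28 (2011).
\end{thebibliography}

\end{document}
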